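# Competitive Erosion has Gaussian Fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In competitive erosion, blue and red random walkers leave two sources in turn, and each captures the first site of the other color that it meets. Ganguly and Peres showed that on a smooth planar domain the stationary interface follows a hyperbolic geodesic, and they asked about its fluctuations. We find the scaling limit of these fluctuations on every simply connected domain with analytic boundary, with point sources on the boundary as in Propp's original formulation. The centered displacement of the interface, in lattice units, converges to a log-correlated Gaussian field. This field is the stationary solution of a stochastic heat equation for a weighted half-Laplacian. Unlike the geodesic, it is not conformally invariant. The proof uses neither reversibility nor a formula for the stationary measure.

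## 1. Interface fluctuations

*Competitive erosion*, proposed by Propp in 2003, is a Markov chain on the blue–red colorings of a finite connected graph. Let $\eta_t$ be the indicator of the blue set. In round $t$, a simple random walk from the blue source runs until it first stands on a red site $X_t$, which turns blue. An independent walk from the red source then runs until it first stands on a blue site $Y_t$, which turns red. Thus
$$\eta_{t+1}=\eta_t+\delta_{X_t}-\delta_{Y_t}.$$

Ganguly, Levine, Peres and Propp [GLPP] proved that a flat interface forms on the cylinder. Ganguly and Peres [GP] proved that on a smooth planar domain, with sources spread over small discs, the interface is close to a hyperbolic geodesic. Both results are laws of large numbers. Fluctuations head the list of further directions in [GP, Section 2], which points to the results for internal DLA as a model.

Later work treats coinciding sources on $\mathbb Z$ [GLS] and a continuum version of the dynamics [VW]. Fluctuations on the cylinder are the subject of a talk by Nicoletti [N]. We know of no earlier proof of a scaling limit for the stationary fluctuations in a two-dimensional geometry.

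### 1.1. Formal definitions and setup

Let $U\subset\mathbb C$ be a bounded domain whose boundary is an analytic Jordan curve. Fix distinct points $x_B,x_R\in\partial U$ and $\alpha\in(0,1)$. The graph $U_n$ has vertex set $U\cap n^{-1}\mathbb Z^2$, and its edges are the nearest-neighbor segments contained in $U$. The sources $o_B,o_R$ are vertices nearest to $x_B,x_R$. Let $(\eta_t)_{t\in\mathbb Z}$ be any stationary version of the chain with $k=\lfloor\alpha|U_n|\rfloor$ blue sites.

Let $\Psi=g+\mathrm i g^*$ map $U$ conformally onto the strip $\mathbb R\times(0,1)$, with $g\to+\infty$ at $x_B$, $g\to-\infty$ at $x_R$, and $\operatorname{area}\{g>0\}=\alpha\operatorname{area}(U)$. Let $\Phi$ be its inverse. The predicted interface is the geodesic $\Gamma=\{g=0\}$. Put
$$\gamma(y)=\Phi(0,y),\qquad m(y)=|\gamma'(y)|^2,\qquad 0\le y\le1 .$$
The weight $m$ is smooth and positive. For functions on $[0,1]$, the inner product $(\cdot,\cdot)$ and the norms $\|\cdot\|_p$ refer to $m\,dy$. Let $|\partial|$ be the Neumann half-Laplacian, which kills constants and multiplies $e_j(y)=\sqrt2\cos(\pi jy)$ by $\pi j$. Define the self-adjoint operators
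$$A=\frac2m\,|\partial|,\qquad P_s=e^{-sA}.$$

For a Lipschitz function $f$ on $\overline U$, write $\|f\|_{\rm Lip}=\sup|f|+\sup|\nabla f|$. The *fluctuation field* is
$$\mathcal H^n_t(f)=\frac1n\sum_{x\in U_n}\big(\eta_{\lfloor n^2t\rfloor}(x)-\mathbb E\eta_0(x)\big)f(x),\qquad t\in\mathbb R .$$
Moving the interface by one lattice spacing changes it by an amount of order one.

**Theorem 1.1 (Main result).** *As $n\to\infty$, the finite-dimensional distributions of $(\mathcal H^n_t(f))_{t,f}$ converge to those of a centered Gaussian field $\mathcal H$. For $t_1\le t_2$ and $F_i=f_i\circ\gamma$,*
$$\mathbb E\,\mathcal H_{t_1}(f_1)\mathcal H_{t_2}(f_2)=2\int_0^\infty\operatorname{Cov}\big(P_sF_1(\theta),\,P_{s+t_2-t_1}F_2(\theta)\big)\,ds,\tag{1.1}$$
*where $\theta$ is uniform on $[0,1]$.*

Write $\mathcal H_t(f)=(\mathfrak h_t,f\circ\gamma)$, so that the interface is informally the curve $g=-\mathfrak h_t(g^*)/n$. Then (1.1) says that $\mathfrak h$ is the stationary solution of
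$$m\,\partial_t\mathfrak h=-2|\partial|\mathfrak h+\sqrt2\Big(\dot W-\int_0^1\dot W\,dy\Big),\qquad\int_0^1\mathfrak h\,m\,dy=0,\tag{1.2}$$
where $\dot W$ is space-time white noise.

#### 1.1.1. A coupling version of Theorem 1.1

We deduce the main result from the statement that the field is asymptotically a linear function of independent inputs.

**Theorem 1.2.** *There are independent uniform variables $\theta^B_t,\theta^R_t$, $t\in\mathbb Z$, jointly stationary with the chain, and numbers $\varepsilon_n\to0$, such that for every Lipschitz $f$, with $F=f\circ\gamma$,*
$$\mathbb E\Big|\mathcal H^n_0(f)-\frac1n\sum_{t\ge1}\big[P_{t/n^2}F(\theta^B_{-t})-P_{t/n^2}F(\theta^R_{-t})\big]\Big|\le\varepsilon_n\|f\|_{\rm Lip}.$$

### 1.2. Comparison with IDLA

Jerison, Levine and Sheffield [JLS] proved that the fluctuations of internal DLA (IDLA) converge to a variant of the Gaussian free field; see [BSY] for recent work on cylinders. Equation (1.2) is the two-sided analogue of their picture, in which noise competes with harmonic smoothing.

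Their proof uses the fact that a harmonic function summed over the cluster is a martingale. In competitive erosion, walkers arrive from both sides, and the natural test functions have a kink along $\Gamma$. The kink produces a drift that depends on the microscopic shape of the interface. Even if the interface were located to within a bounded number of lattice spacings, the uncertainty in this drift would be as large as the fluctuations themselves.

Replacing such a drift by a linear function of the field is known as a Boltzmann–Gibbs principle [BR]. The classical proofs start from an explicit invariant measure, and none is available here.

### 1.3. Remarks about Theorems 1.1 and 1.2

i. Let $F$ have mean zero for $m\,dy$. Since $m$ is bounded above and below, $\operatorname{Var}\mathcal H_0(f)\asymp(F,A^{-1}F)$. The right side is the covariance form of the Neumann Gaussian free field restricted to $\Gamma$. When $m$ is constant, the two forms are proportional.

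ii. The variance of $\mathcal H_0(f)$ vanishes only for constant $F$. So $\int\mathfrak h_0m\,dy=0$ is the only linear relation that $\mathfrak h_0$ satisfies, and its law determines $m$ up to a constant factor. The weight $m$ is not a conformal invariant, and therefore neither is $\mathfrak h$.

iii. Theorem 1.2 gives $\mathbb E|\mathcal H^n_t(f)|\le C\|f\|_{\rm Lip}$. By Fourier expansion on a torus containing $\overline U$, convergence at finitely many times also holds in $H^{-s}$ for $s>3$.

## 2. Additional remarks and future directions

1. **Centering.** We center by the expectation. By Lemma 6.1, centering by $\mathbf 1\{g>0\}$ instead would shift the field by a deterministic amount of size at most $(\log n)^C$. We do not identify this shift.
2. **Mixing.** The limit relaxes at the rate $\lambda_1$, the smallest positive eigenvalue of $A$. This suggests cutoff at $\lambda_1^{-1}n^2\log n$ rounds. We do not prove this, nor tightness in path space.
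3. **Higher dimensions.** Our argument uses the divergence of the variance of the height across scales. It therefore does not apply in dimensions three and above.

## 3. Main ideas and organization of the article

We describe the interface by two functions on $[0,1]$. The *height* $h$ is the excess of blue sites near $\gamma(y)$. The *pressure* $z$ is the difference at $\gamma(y)$ of the Green functions of the two stopped walkers. Conservation of mass gives $\partial_th\approx-Az+\text{noise}$. The task is to show that the *defect* $D=z-h$ averages to something deterministic. This takes three steps.

1. *The defect is small.* The mean square increment of $\eta_t$ in the discrete $H^{-1}$ norm satisfies an exact identity. Over short times, the noise nearly accounts for the whole increment. What is left over controls $D$, which is of size $O(\log\log n)$.
2. *Given the recent noise, the pressure is a monotone function of the height.* Drive two copies of the chain by the same walks. Their discrepancies move as annihilating random walks. By recurrence, the two copies soon become locally ordered.
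3. *Older noise smooths this unknown function.* It adds to the height an independent Gaussian whose standard deviation is much larger than $\log\log n$. Averaging over this Gaussian erases the influence of the remote past on $D$.

Stopped Green functions and their energies come from [GLPP, GP]. The $H^{-1}$ norm is classical for Stefan problems [Br]. Step 2 is modeled on the coupling arguments of Liggett [Li] and Funaki and Spohn [FS], and Step 3 is in the spirit of the Mermin–Wagner argument.

Section 4 states the technical results, carries out Step 3 and proves the theorems. Sections 5 and 6 contain the basic estimates. Section 7 is Step 1, Section 8 derives the linear equation, and Section 9 is Step 2. Deterministic lemmas are proved in the Appendix.

### 3.1. More notation and conventions

Constants $C,c>0$ depend only on $U,x_B,x_R,\alpha$, and $n$ is large. Put
$$\Lambda=\log n,\quad \ell=\lceil e^{(\log\Lambda)^2}\rceil,\quad K=\log\ell,\quad T=n\ell,\quad\delta=T/n^2 .$$
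We write $a\preceq b$ for $a\le C\Lambda^Cb$. A quantity is *negligible* if it is $\preceq\ell^{-c}$; it is then smaller than every negative power of $\Lambda$. A scale $r$ is *admissible* if $e^{-\Lambda^{3/4}}\le r\le\ell^{-8}$. We write $V^\circ=V-\mathbb EV$.

The *noise* of round $t$ consists of its two walks, continued forever, and some auxiliary independent randomness. Let $\mathcal F_t$ be generated by $(\eta_s)_{s\le t}$ and the noise of the rounds before $t$. *Block* $i$ consists of rounds $iT,\dots,(i+1)T-1$.

On $U_n$, let $\langle\cdot,\cdot\rangle$ be the counting inner product, and put
$$Lq(x)=\sum_{x'\sim x}(q(x)-q(x')),\qquad\mathcal E(q,f)=\langle q,Lf\rangle,\qquad\mathcal E(q)=\mathcal E(q,q).$$
If $\zeta$ has sum zero, let $\|\zeta\|_{-1}^2=\langle\zeta,L^{-1}\zeta\rangle$. Thus $\|\delta_x-\delta_{x'}\|^2_{-1}=R_{\rm eff}(x,x')$.

Let $\bar q$ extend $q$ to the plane by its value at a nearest vertex. Let $\tilde q$ agree with $\bar q$ on $n^{-1}\mathbb Z^2$ and be affine on the two halves of each lattice square, cut along a fixed diagonal. We use three standard consequences of smoothness. Every point of $\overline U$ is within $C/n$ of a vertex. Vertices at distance $s/n$ are joined by at most $Cs$ edges. All bounded faces of $U_n$ are lattice squares.

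For $F=F_0+\sum_{j\ge1}F_je_j$ on $[0,1]$, define
$$\hat F=F_0+\sum_{j\ge1}F_je^{-\pi j|g|}e_j(g^*),\qquad\|F\|_*=\|\hat F\|_{\rm Lip}.$$
This is the harmonic extension of $F$ from $\Gamma$ to $U$ with Neumann conditions on $\partial U$. The jump of its normal derivative across $\Gamma$ shows that $\|AF\|_\infty\le C\|F\|_*$.

## 4. Proofs of Theorems 1.1 and 1.2

### 4.1. The main technical results

Count the steps that the blue walker takes from $x$ in round $t$, and subtract those of the red walker. Let $u_t(x)$ be the conditional expectation of this number given $\mathcal F_t$, divided by $\deg x$. It is a function of $\eta_t$. With $v=T^{-1}\sum_{0\le t<T}u_t$, define
$$h(y)=\int_{-n}^n\big(\bar\eta_0(\Phi(s/n,y))-\mathbf 1\{s>0\}\big)ds,\qquad z(y)=n\,\tilde v(\gamma(y)),\qquad D=z-h .$$
The corresponding objects for block $i$ are $h_i,z_i,D_i$. They are $\mathcal F_{(i+1)T}$-measurable.

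**Lemma 4.1.** *The semigroup $P_s$ is Markov and has a symmetric kernel $p_s$ with respect to $m\,dy$.*

(i) *For $s\le1$, $p_s(y,y')\asymp\min(1/s,\,s/|y-y'|^2)$. For $s\ge1$, $p_s$ is within $Ce^{-cs}$ of a constant.*

(ii) *If $s\ge1/n$ and $|\varphi|\le1$, then $\|P_s\varphi\|_*\preceq1+1/s$. The norms of $AP_s$ on $L^\infty$ and on $L^1$ obey the same bound.*

In particular, if $r$ is admissible and $s\ge r$, the functions $p_s(y,\cdot)$, $P_s\varphi$, $AP_s\varphi$ and $A^2P_s\varphi$ have $\|\cdot\|_*$-norm at most $n^{o(1)}$.

**Lemma 4.2.** (i) *There are independent uniform variables $\theta^B_t,\theta^R_t$, given by fixed functions of the noise of round $t$, such that*
$$|X_t-\gamma(\theta^B_t)|+|Y_t-\gamma(\theta^R_t)|\le C\ell/n$$
*outside an event of negligible probability.*

(ii) *We have $\mathbb E\|h\|_2^2\preceq1$ and $\mathbb E\|z\|_1\preceq1$.*

(iii) *We have $\mathbb E\sup_{\|f\|_{\rm Lip}\le1}|\mathcal H^n_0(f)-(h^\circ,f\circ\gamma)|\preceq n^{-1/2}$.*

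**Proposition 4.3 (Size of the defect).** *There is an $\mathcal F_T$-measurable decomposition $D=D^{(2)}+D^{(1)}$ with $\mathbb E\|D^{(2)}\|_2^2\le CK$ and $\mathbb E\|D^{(1)}\|_1$ negligible.*

Let $\xi_t=\delta_{\theta^B_t}-\delta_{\theta^R_t}$, and let $\Xi_i=n^{-1}\sum\xi_t$, summed over block $i$. For a measure $\Xi$, write $P_s\Xi(y)=\Xi(p_s(y,\cdot))$. Given $r$, define the contributions of the noise and of the defect with age in $[a,b)$:
$$N[a,b]=\sum_{a\le j\delta<b}P_{r+j\delta}\Xi_{-j-1},\qquad I[a,b]=\delta\sum_{a\le j\delta<b}AP_{r+j\delta}D^\circ_{-j-1}.$$

**Proposition 4.4 (Linear equation).** *For admissible $r$, $\ \mathbb E\|P_rh^\circ-N[0,\Lambda]+I[0,\Lambda]\|_1$ is negligible.*

**Proposition 4.5 (Monotone law).** *Let $r$ be admissible, $\kappa=1/\Lambda$, $H=P_rh(y)$ and $Z=P_rz(y)$. There are random nondecreasing functions $\beta_y:\mathbb R\to[-\infty,\infty)$, determined by the noise of the rounds $t\ge-r\ell^7n^2$, such that*
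$$\beta_y(H-2\kappa)-\kappa\le Z\le\beta_y(H+\kappa)\tag{4.1}$$
*outside a set of $\mathbb P\otimes dy$-measure at most $C/\Lambda$.*

### 4.2. The defect forgets the past

Let $s_0$ be $1/\Lambda$, rounded up to a multiple of $\delta$.

**Theorem 4.6.** *There is an admissible $r$ such that*
$$\mathbb E\big\|\mathbb E[P_rD^\circ\mid\mathcal F_{-s_0n^2}]\big\|_1\le CK\Lambda^{-1/32}.$$

*Proof. Choice of scale.* Split $I=I^{(2)}+I^{(1)}$ according to Proposition 4.3. By Lemma 4.1(ii), $\mathbb E\|I^{(1)}[a,b]\|_1$ is negligible for all $0\le a<b\le\Lambda$. Let $(\varphi_l)$ be an orthonormal eigenbasis of $A$, with eigenvalues $\lambda_l$. Minkowski's inequality and stationarity, applied to each coordinate, give
$$\mathbb E\|I^{(2)}[a,b]\|_2^2\le\sum_l\mathbb E(D^{(2)},\varphi_l)^2\Big(\int_{r/2}^{r+b}\lambda_le^{-\lambda_ls}ds\Big)^2\le CK.\tag{4.2}$$

Let $Q=e^{\Lambda^{1/4}}$, and consider the admissible scales $r=Q^{-3i}$ for $1\le i\le\Lambda^{1/4}$. Let $s_1$ and $s_2$ be $r\ell^7$ and $rQ$, rounded up to multiples of $\delta$. Then $s_1<s_2<s_0$. The intervals $[r/2,r+s_2]$ are disjoint for different $i$. So for each $l$, the integrals in (4.2) with $b=s_2$ sum to at most one. We may therefore fix one of these scales with
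$$\mathbb E\|I^{(2)}[0,s_2]\|_2^2\le CK\Lambda^{-1/4}.\tag{4.3}$$

*Decomposition of the height.* Fix $y$. The variable $N[s_1,s_2](y)$ is a sum of independent centered terms of size at most $n^{-1+o(1)}$. By Lemma 4.1(i), its variance satisfies $\sigma^2\asymp\log(s_2/s_1)\asymp\Lambda^{1/4}$. The $L^1$ Berry–Esseen theorem bounds its Wasserstein distance from $\mathcal N(0,\sigma^2)$ by a constant times the largest term size. So it is within $n^{-1/2}$, in $L^1$, of a variable $G\sim\mathcal N(0,\sigma^2)$ built from the same noise and extra independent randomness.

Put
$$W=P_r\mathbb Eh+N[0,s_1]+N[s_2,s_0],\qquad V=N[s_0,\Lambda]-I^{(2)}[s_2,\Lambda],$$
and let $H^*=W(y)+G+V(y)$. Lemma 4.1(i) and (4.2) give $\mathbb E\|V\|_2^2\le C\log(1/s_0)+CK\le CK$. Proposition 4.4 and (4.3) give
$$\int_0^1\mathbb E|H-H^*|\,dy\le C\sqrt K\Lambda^{-1/8}.$$

Write $\mathcal G=\mathcal F_{-s_0n^2}$. Since $V$ is $\mathcal F_{-s_2n^2}$-measurable, $G$ is independent of $(\beta_y,W,V,\mathcal G)$. Also, $(\beta_y,W,G)$ is independent of $\mathcal G$.

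*Smoothing.* Let $\varepsilon=\Lambda^{-1/16}$ and $M=\Lambda^{1/32}$. Let $[\cdot]_M$ denote truncation to $[-M,M]$, and put $\psi(x)=[\beta_y(x)-x]_M$. Outside a set of measure $C\sqrt K\Lambda^{-1/16}$, both (4.1) and $|H-H^*|\le\varepsilon$ hold. Monotonicity of $\beta_y$ then yields
$$\psi(H^*-2\varepsilon)-4\varepsilon\le[Z-H]_M\le\psi(H^*+2\varepsilon)+4\varepsilon .$$

The convolution of $\psi$ with the law of $G$ is $(M/\sigma)$-Lipschitz. Integrating out $G$ and using the two independence statements, we get
$$\big|\mathbb E[\psi(H^*\pm2\varepsilon)\mid\mathcal G]-\mathbb E\psi(W(y)+G)\big|\le\frac M\sigma\big(\mathbb E[\,|V(y)|\mid\mathcal G]+2\varepsilon\big).$$

Finally, $Z-H=P_rD(y)$. By Proposition 4.3, removing the truncation costs at most $CK/M$ in $L^1(\mathbb P\otimes dy)$. Hence $\mathbb E[P_rD\mid\mathcal G]$ is within
$$C\big(K/M+\varepsilon+M\sqrt K\Lambda^{-1/16}+M\sqrt K\Lambda^{-1/8}\big)\le CK\Lambda^{-1/32}$$
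of a deterministic function. It is within twice this distance of its mean. ∎

### 4.3. Completing the proofs

*Proof of Theorem 1.2.* Assume $\|f\|_{\rm Lip}\le1$, and take $r$ from Theorem 4.6. Since $F$ is Lipschitz, $\|AF\|_2\le C$. Thus $\varphi_s=AP_sF$ satisfies
$$\|\varphi_s\|_2\le Ce^{-cs},\qquad\|\varphi_s\|_\infty\le Cs^{-1/2}e^{-cs}.$$
In particular, $\|F-P_{2r}F\|_\infty\le C\sqrt r$. By Lemma 4.2 and Proposition 4.4, up to errors that tend to zero in $L^1$,
$$\mathcal H^n_0(f)\approx(P_rh^\circ,P_rF)\approx\sum_{0\le j\delta<\Lambda}\Xi_{-j-1}(P_{2r+j\delta}F)-\delta\sum_{0\le j\delta<\Lambda}(P_rD^\circ_{-j-1},\varphi_{r+j\delta}).$$
The first sum differs from the series in the theorem by a centered variable of variance $O(r^2+e^{-c\Lambda})$.

In the second sum, replace each $D_i^\circ$ by $D_i^{(2)}-\mathbb E[D_i^{(2)}\mid\mathcal F_{iT-s_0n^2}]$. By Theorem 4.6 and Proposition 4.3, this costs $O(K\Lambda^{-1/32})$ in $L^1$. The new terms are orthogonal when their indices differ by more than $s_0/\delta$. Their sum therefore has second moment $O(Ks_0)$, which tends to zero. All bounds are uniform in $f$. ∎

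*Proof of Theorem 1.1.* By stationarity, Theorem 1.2 applies at every time with the same variables $\theta$. The approximating series have independent centered terms of size $O(1/n)$. Their covariances are Riemann sums for (1.1). The Lindeberg theorem finishes the proof. ∎

## 5. Properties of the Green function

Call $\{|g|\le3\}$ the *core* of $U$. The following lemmas are proved in the Appendix.

**Lemma 5.1.** *Suppose $Lg_n=\delta_{o_B}-\delta_{o_R}$. For every edge $xx'$ in the core,*
$$|(g_n-g)(x)-(g_n-g)(x')|\le\frac{C\Lambda}{n\,(1+n\operatorname{dist}(x,\partial U))}.$$
*For some constant $a_n$, we have $|g_n-a_n-g|\preceq1/n$ on the core. Off the core, $g_n-a_n$ has the sign of $g$ and modulus at least $2$.*

**Lemma 5.2.** *Always $R_{\rm eff}(x,x')\le C\Lambda$. If $x$ and $x'$ are at distance at least $1/\Lambda$ from each other and from $\partial U$, then $R_{\rm eff}(x,x')\le\Lambda/\pi+C\log\Lambda$.*

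**Lemma 5.3.** *For every function $q$ on $U_n$ and every $F$ with $\|F\|_*<\infty$,*
$$|\mathcal E(q,\hat F)-(\tilde q\circ\gamma,AF)|\le C\|F\|_*\sqrt{\mathcal E(q)/n},\qquad\mathcal E(\hat F)^{1/2}\le(F,AF)^{1/2}+C\|F\|_*/\sqrt n .$$

## 6. Energy estimates and exit points

### 6.1. The energy identity

The blue walker steps only from sites that are blue in $\eta_t$, and the red walker only from sites that are red in $\eta_t$. Hence their Green functions are $u_t^+$ and $u_t^-$, and
$$\eta_tu_t=u_t^+,\qquad\mathbb P(X_t=\cdot\mid\mathcal F_t)=\delta_{o_B}-Lu_t^+,\qquad\mathbb P(Y_t=\cdot\mid\mathcal F_t)=\delta_{o_R}-Lu_t^- .\tag{6.1}$$
Also, $|u_t|\le\max R_{\rm eff}\le C\Lambda$.

By stationarity, $X_0$ and $Y_0$ have the same law. So $g_n:=\mathbb Eu_0$ solves $Lg_n=\delta_{o_B}-\delta_{o_R}$. Put $w_t=n(u_t-g_n)$. From now on, $q$ denotes the average of $w_t$ over block $0$, and $q_i$ its average over block $i$. Then $v=g_n+q/n$ and $z^\circ=\tilde q\circ\gamma$. Moreover,
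$$\mathbb E[\eta_{t+1}-\eta_t\mid\mathcal F_t]=-Lw_t/n.\tag{6.2}$$

Let $\mathsf R=\mathbb ER_{\rm eff}(X_0,Y_0)$. If $\zeta$ is $\mathcal F_t$-measurable and has sum $k$, expanding the square gives
$$\mathbb E\|\eta_{t+1}-\zeta\|_{-1}^2-\mathbb E\|\eta_t-\zeta\|_{-1}^2=\mathsf R-2\,\mathbb E\langle\eta_t-\zeta,u_t-g_n\rangle .$$
We use this twice. First take $\zeta=\mathbb E\eta_0$, and put $b=\mathbb Eu_0^+-g_n^+=\mathbb Eu_0^--g_n^-\ge0$. Then
$$\sum_xb(x)+\mathbb E\sum_x(g_n^+-\eta_0g_n)(x)=\mathsf R/2\le C\Lambda.\tag{6.3}$$
Next take $\zeta=\eta_0$ and sum over $0\le t<T$. We have $\mathbb E\langle\eta_t-\eta_0,g_n\rangle=0$, and the average of $u_t^+$ is at least $v^+$. Therefore
$$\frac1T\,\mathbb E\|\eta_T-\eta_0\|_{-1}^2+2\,\mathbb E\sum_x(v^+-\eta_0v)(x)\le\mathsf R.\tag{6.4}$$
All summands in (6.3) and (6.4) are nonnegative.

Call $x$ *wrong* if $\eta_0(x)\ne\mathbf 1\{g(x)>0\}$. Put $d(x)=\operatorname{dist}(x,\Gamma)+1/n$.

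**Lemma 6.1.** *For $g_n=\mathbb Eu_0$, Lemma 5.1 holds with $|a_n|\preceq1/n$. Moreover, $\mathbb E\sum_{x\text{ wrong}}d(x)\preceq1$. In particular, the expected number of wrong sites is $\preceq n$.*

*Proof.* By symmetry assume $a_n>0$, and let $a=\min(a_n,1)$. Suppose $a$ exceeds a large power of $\Lambda$ divided by $n$. Then $g_n\ge a/4$ on $\{g>-a/2\}$. This set has at least $k+can^2$ vertices, so at least $can^2$ of them are red. Now (6.3) gives $a^2n^2\le C\Lambda$, a contradiction.

Thus, outside a strip of width $\preceq1/n$ around $\Gamma$, the function $g_n$ has the sign of $g$ and $|g_n|\ge cd$. The strip contains $\preceq n$ vertices. The second claim follows from (6.3). ∎

### 6.2. Exit points

**Lemma 6.2.** *If $\|f\|_{\rm Lip}\le1$, then $|\mathbb Ef(X_0)-\int_0^1f\circ\gamma\,dy|\preceq1/n$. The same holds for $Y_0$.*

*Proof.* Let $\nu=\delta_{o_B}-Lg_n^+$. It is supported on endpoints of edges across which $g_n$ changes sign. These lie within distance $\preceq1/n$ of $\Gamma$, and $|\nu(x)|\preceq1/n$ by Lemma 5.1. By (6.1),
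$$\mathbb Ef(X_0)=\langle\nu,f\rangle-\langle b,Lf\rangle .$$
The last term is $\preceq1/n$, by (6.3) and the bound $|Lf|\le C/n$.

In the first term we may cut $f$ off so that it is supported in $\{|g|\le2\}$. Then $\langle\nu,f\rangle=-\mathcal E(g_n^+,f)$. By Lemma 5.1, the absolute increments of $g_n^+-g^+$ over the edges of the core have sum $\preceq1$. So we may replace $g_n^+$ by $g^+$ at a cost $\preceq1/n$.

On the core, the gradient of the interpolation of $g^+$ differs from $\nabla g^+$ by $O(1/n)$ in $L^1$. Hence
$$-\mathcal E(g^+,f)=-\int_{\{g>0\}}\nabla g\cdot\nabla\tilde f+O(1/n)=\int_0^1\tilde f\circ\gamma\,dy+O(1/n),$$
where the second equality is computed in the strip. Since $|\tilde f-f|\le C/n$, the lemma follows. ∎

*Proof of Lemma 4.2(i).* Consider the blue walk of round $0$, and let $\tau$ be the time at which it captures $X_0$. Put $a=\sqrt\ell/n$. Let $\sigma_\pm$ be the first time the continued walk enters $\{g\le\pm a\}$, and let $X^*$ be its position at $\sigma_+$.

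Lemma 6.2 gives $\mathbb P(\tau<\sigma_+)\le\mathbb P(g(X_0)>a)\preceq\ell^{-1/2}$. Next, $-Lg_n^-=\nu-\delta_{o_R}\le|\nu|$. By optional stopping, the mean of $g_n^-$ at time $\tau\wedge\sigma_-$ is at most
$$\langle\mathbb Eu_0^+,|\nu|\rangle=\langle g_n^++b,|\nu|\rangle\preceq1/n .$$
At time $\sigma_-$ we have $g_n^-\ge a/2$. Hence $\mathbb P(\sigma_-\le\tau)\preceq\ell^{-1/2}$.

By the maximum principle, the Green function of the walk stopped at $\sigma_+$ is at most $g_n$ on $\{g>a\}$. So each value of $X^*$ has probability $O(a)$. The probability that $X^*$ is within $2\ell/n$ of $\partial U$ is therefore $O(a\ell)$.

From any other value of $X^*$, follow the walk for $\ell^{3/2}$ steps. It stays within $\ell/n$ of $X^*$ with probability $1-O(\ell^{-1/2})$. It enters $\{g\le-a\}$ with probability $1-O(\ell^{-1/4})$. Altogether, $|X_0-X^*|\le\ell/n$ outside an event of negligible probability.

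By Lemma 6.2 and Kantorovich duality, the law of $X^*$ can thus be coupled with a uniform $\theta$ so that $|X^*-\gamma(\theta)|\le2\ell/n$ outside an event of negligible probability. Sample $\theta^B_0$ from this coupling, given $X^*$, using auxiliary randomness. The point $X^*$ depends only on the continued blue walk. Construct $\theta_0^R$ independently from the red walk, and do the same in every round. ∎

By Lemma 4.2(i), the pair $(X_0,Y_0)$ meets the conditions of Lemma 5.2 with probability $1-O(1/\Lambda)$. Therefore
$$\mathsf R\le\Lambda/\pi+C\log\Lambda.\tag{6.5}$$

### 6.3. Energy of the pressure

**Lemma 6.3.** *We have $\mathbb E\,\mathcal E(w_0)\preceq n$ and $\mathbb E\,\mathcal E(q)\preceq n/\ell$.*

*Proof.* Write $u=u_0$. Since $\mathbb Eu=g_n$, (6.2) gives
$$\mathbb E\,\mathcal E(u-g_n)=\mathbb E\langle u,L(u-g_n)\rangle=\mathbb E[u(Y_0)-u(X_0)]\le\mathbb E[u^+(Y_0)+u^-(X_0)].$$
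Exit points with $|g|>1$ contribute $\preceq1/n$, by Lemma 6.2. Let $\sum'$ run over the edges $xx'$ in the core with $x$ blue and $x'$ red. By (6.1), the remaining exit points contribute at most
$$2\,\mathbb E\sum{}'u^+(x)u^-(x')\le\tfrac12\,\mathbb E\sum{}'(u(x)-u(x'))^2\le\tfrac34\,\mathbb E\,\mathcal E(u-g_n)+\tfrac32\,\mathbb E\sum{}'(g_n(x)-g_n(x'))^2 .$$
The expected number of such edges is $\preceq n$ by Lemma 6.1, so the last term is $\preceq1/n$. Absorbing the first term on the left proves the first bound.

By (6.2), $(T/n)Lq$ equals $\eta_0-\eta_T$ plus a sum of $T$ martingale differences. That sum has mean square norm at most $T\mathsf R$ in $\|\cdot\|_{-1}$. By (6.4), so does $\eta_0-\eta_T$. Hence $\mathbb E\,\mathcal E(q)\le4n^2\mathsf R/T$. ∎

## 7. Proof of Proposition 4.3

### 7.1. Comparing height and pressure along a line

Fix $y$, and write $\chi(s)=\bar\eta_0(\Phi(s/n,y))$. We have
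$$h(y)^2\le2\int_{-n}^n|\chi(s)-\mathbf 1\{s>0\}|\,|s|\,ds .$$
Integrating in $y$ and using Lemma 6.1 gives $\mathbb E\|h\|_2^2\preceq1$.

*Proof of Lemma 4.2(iii).* Lemma 6.1 gives $\mathbb E\sum_x|\eta_0^\circ(x)|d(x)\preceq1$. We first replace $n^{-1}\langle\eta_0^\circ,f\rangle$ by $n\int_U\bar\eta_0^\circ f$. Every cell has area $n^{-2}$, except those within $C/n$ of $\partial U$. Only $O(\sqrt n)$ of these boundary cells have $d\le n^{-1/2}$, so the sum of $|\eta_0^\circ|$ over all of them has mean $\preceq\sqrt n$. They contribute an error of mean $\preceq n^{-1/2}$.

Now pass to the strip. Discard $\{|g|>1\}$, and replace $(f\circ\Phi)|\Phi'|^2$ by its value $f(\gamma(y))m(y)$ on the middle line. The result is $(h^\circ,f\circ\gamma)$. These changes, and the variation of $f$ within cells, cost at most $Cn^{-1}\sum_x|\eta^\circ_0(x)|d(x)$, uniformly in $f$. ∎

Let $\mathsf v(s)=n\bar v(\Phi(s/n,y))$. Let $\mathsf g(s)$ be the largest absolute increment of $q$ over an edge within $C/n$ of $\Phi(s/n,y)$. Define the mismatch and the energy on the line by
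$$\mathsf j(y)=\int_{-n}^n(\mathsf v^+-\chi\mathsf v)\,ds,\qquad\mathsf e(y)=\int_{-n}^n\mathsf g^2\,ds .$$
Then
$$\|\mathsf j\|_1\le C\sum_x(v^+-\eta_0v)(x),\qquad\|\mathsf e\|_1\le C\mathcal E(q)/n.\tag{7.1}$$
Let $\mathsf o(y)$ be the indicator that $y$ is within $n^{-1/2}$ of $\{0,1\}$.

**Lemma 7.1.** *For every $y$, we have $|z|\preceq1+|h|+\sqrt{\mathsf j}+\mathsf e$. Moreover, $|z-h|\le C(1+\sqrt{\mathsf j})+\mathsf r$, where*
$$0\le\mathsf r\preceq\mathsf o+\mathsf e+\sqrt{\mathsf e|z|}+n^{-1/3}|z|+(1+h^2+\mathsf j)/n .$$
*The same holds if $(v,q)$ is replaced throughout by $(u_0,w_0)$.*

*Proof.* Put $\mathsf b=1+\Lambda^C\mathsf o$. Apply Lemma 5.1 to $g_n$, and the Cauchy–Schwarz inequality to $q$. For $|s|\le n$, this gives
$$|\mathsf v(s)-(s+z)|\le C\big(\mathsf b+\mathsf g(s)+\sqrt{\mathsf e|s|}\big)+n^{-1/3}|s| .$$
The right side is at most $|s+z|/2$ provided that
$$\mathsf g(s)\le1\quad\text{and}\quad|s+z|\ge s_*:=C'\big(\mathsf b+\mathsf e+\sqrt{\mathsf e|z|}+n^{-1/3}|z|\big).$$
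These conditions exclude a set of length at most $\mathsf e+2s_*$. At every other point with $\chi(s)\ne\mathbf 1\{s+z>0\}$, the integrand of $\mathsf j$ is at least $|s+z|/2$. Such points therefore occupy length at most $\sqrt{8\mathsf j}$.

Let $z_*$ be $z$ truncated to $[-n,n]$. Since $h-z_*=\int_{-n}^n(\chi-\mathbf 1\{s+z>0\})\,ds$, we obtain
$$|h-z_*|\le\sqrt{8\mathsf j}+\mathsf e+2s_* .\tag{7.2}$$
As $|v|\le C\Lambda$, we have $|z|\le C\Lambda|z_*|$. Insert this in $s_*$ and absorb the terms containing $|z_*|$. This proves the first claim.

The first claim implies $|z-z_*|\le|z|\mathbf 1\{|z|>n\}\preceq\mathsf e+(1+h^2+\mathsf j)/n$. With (7.2), this proves the second. ∎

Lemma 7.1, together with (7.1), (6.4) and Lemma 6.3, gives $\mathbb E\|z\|_1\preceq1$. This completes the proof of Lemma 4.2(ii). It also shows that $\mathbb E\|\mathsf r\|_1$ is negligible.

For $(u_0,w_0)$ we have $\mathsf j=0$ by (6.1), and $\mathbb E\|\mathsf e\|_1\preceq1$. Hence $\mathbb E\|\tilde w_0\circ\gamma\|_1\preceq1$, and Lemma 5.3 yields
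$$\mathbb E\sup_{\|F\|_*\le1}|\mathcal E(w_0,\hat F)|\preceq1.\tag{7.3}$$
This supremum is also bounded deterministically by a power of $n$.

### 7.2. The noise nearly accounts for the whole increment

**Lemma 7.2.** *We have $T^{-1}\mathbb E\|\eta_T-\eta_0\|_{-1}^2\ge\Lambda/\pi-CK$.*

*Proof.* We test the increment against the potential generated by the noise. Let $J=\lfloor n/\ell^2\rfloor$, and define
$$F_t=\sum_{j=1}^J\frac{\xi_t(e_j)}{2\pi j}\,e_j,\qquad S_t=\frac1n\sum_{0\le s<t}F_s .$$
The functions $F_t$ are independent and centered, and
$$\mathbb E(F_t,AF_t)=\mathbb E\,\xi_t(F_t)=\sum_{j\le J}\frac1{\pi j}=:\Sigma\ge\frac\Lambda\pi-CK .$$

The function $e^{\mp\pi\Psi}$ is smooth on the closure of $\{\pm g>0\}$. So on each side of $\Gamma$, $|\nabla\hat e_j|\le Cj$ and $|\nabla^2\hat e_j|\le Cj^2$. It follows that $\|F_t\|_\infty\le C\Lambda$ and $\|F_t\|_*\le CJ$. By orthonormality, $\mathbb E|\nabla\hat F_t|^2\le CJ$ at each point.

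Thus, for $t\le T$, the gradient $\nabla\hat S_t$ at a point is a sum of independent centered terms of size $O(\ell^{-2})$ with total variance $O(1/\ell)$. Apply Bernstein's inequality on a net of polynomial size, and note that $\int S_t\,dy=0$. This gives
$$\max_{t\le T}\|S_t\|_*\le C\Lambda\ell^{-1/2}\tag{7.4}$$
outside an event whose probability is smaller than every negative power of $n$.

With $\Delta=(\eta_T-\eta_0)/n$, we have
$$\|\Delta\|_{-1}^2\ge2\langle\Delta,\hat S_T\rangle-\mathcal E(\hat S_T).$$
Since $\mathbb E(S_T,AS_T)=\delta\Sigma$, Lemma 5.3 and (7.4) give $\mathbb E\,\mathcal E(\hat S_T)\le\delta(\Sigma+o(1))$. Next,
$$\mathbb E\langle\Delta,\hat S_T\rangle=\frac1{n^2}\sum_{0\le s,t<T}\mathbb E\big[\hat F_s(X_t)-\hat F_s(Y_t)\big].$$

* The terms with $s>t$ vanish, because $F_s$ is centered and independent of $\mathcal F_s$.
* Each term with $s=t$ equals $\Sigma+o(1)$, by Lemma 4.2(i) and the bound $J\ell/n\le1/\ell$.
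* The terms with $s<t$ contribute $-n^{-2}\sum_t\mathbb E\,\mathcal E(w_t,\hat S_t)$, by (6.2). This is $o(\delta)$ by (7.3) and (7.4).

Hence $\mathbb E\|\Delta\|_{-1}^2\ge\delta(\Sigma-o(1))$, as required. ∎

*Proof of Proposition 4.3.* Insert Lemma 7.2 and (6.5) into (6.4). The terms $\Lambda/\pi$ cancel, so (7.1) gives $\mathbb E\|\mathsf j\|_1\le CK$. Let $D^{(2)}$ be $D$ truncated at the level $C(1+\sqrt{\mathsf j})$ of Lemma 7.1. The remainder $D^{(1)}$ is bounded in modulus by $\mathsf r$. ∎

## 8. Proof of Proposition 4.4

Let $|\varphi|\le1$, and put $F_j=P_{r+j\delta}\varphi$ and $\rho_i(F)=n^{-1}\langle\eta^\circ_{iT},\hat F\rangle$. Let $nM_i(F)$ be the sum over block $i$ of the variables $\hat F(X_t)-\hat F(Y_t)$, each centered by its conditional mean given $\mathcal F_t$. By (6.2), with $i=-j-1$,
$$\rho_{-j}(F_j)-\rho_{-j-1}(F_{j+1})=\rho_i(F_j-F_{j+1})-\delta\,\mathcal E(q_i,\hat F_j)+M_i(F_j).\tag{8.1}$$
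We sum over $0\le j\delta<\Lambda$. Each error below is bounded by a random variable that does not depend on $\varphi$.

*The left side* telescopes. By Lemma 4.2(iii), $\rho_0(F_0)$ equals $(P_rh^\circ,\varphi)$ up to an error of mean at most $n^{-1/2+o(1)}$. At the other end, $\hat F_j$ is uniformly within $Cn^{-c}$ of a constant. Since $\rho_i$ kills constants and $\mathbb E\sum_x|\eta^\circ_0(x)|\preceq n$, that term is negligible.

*The first term on the right.* We have $\|F_j-F_{j+1}-\delta AF_j\|_*\le\delta^2n^{o(1)}$. By Lemma 4.2, the term equals $\delta(h_i^\circ,AF_j)$ up to an error of mean $O(\delta n^{-1/3})$.

*The second term* equals $-\delta(z_i^\circ,AF_j)$ up to an error of mean
$$\preceq\delta\Big(1+\frac1{r+j\delta}\Big)\ell^{-1/2},$$
by Lemmas 5.3, 4.1(ii) and 6.3. These errors have negligible sum. The first two terms thus add up to $-(I[0,\Lambda],\varphi)$ and a negligible error.

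*The third term.* By linearity, $\sum_jM_{-j-1}(F_j)=(N[0,\Lambda]+E,\varphi)$, where
$$E(y)=\sum_j(M_{-j-1}-\Xi_{-j-1})\big(p_{r+j\delta}(y,\cdot)\big).$$
This is a sum of $L^2$-valued martingale differences, one for each round.

Let $\hat p_s(y,\cdot)$ be the harmonic extension of $p_s(y,\cdot)$. For fixed $x$, the function $\hat p_s(\cdot,x)$ is an average of the functions $p_s(\cdot,y')$. Its squared $L^2$ norm is therefore at most $C(1+1/s)$. Splitting according to the event in Lemma 4.2(i), we get, for $s\ge r$,
$$\mathbb E\|\hat p_s(\cdot,X_t)-p_s(\cdot,\theta^B_t)\|_2^2\preceq n^{-1}+(1+1/s)\ell^{-c}.$$
The same holds for $Y_t$. By orthogonality, $\mathbb E\|E\|_2^2$ is at most $C\delta$ times the sum of these bounds over $s=r+j\delta$. It is negligible.

Taking the supremum over $\varphi$ in the summed identity (8.1) proves the proposition. ∎

## 9. Proof of Proposition 4.5

Start two copies $\eta,\eta'$ from independent samples of the stationary law, and drive them by the same noise. Each copy is stationary. Given the noise, they are independent and identically distributed. We run them through the blocks $0\le i\le r\ell^7/\delta$. Primes refer to the second copy.

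### 9.1. Discrepancies as annihilating walks

Place a $+$ particle at each site that is blue in $\eta$ and red in $\eta'$, and a $-$ particle at each site where the reverse holds. By Lemma 6.1, the expected initial number of particles is $\preceq n$.

The two blue walkers travel together until they reach a site that is not blue in both copies. If it is red in both, they both stop. Otherwise it holds a particle. One walker then stops, and the site becomes blue in both copies. We let the other walker carry the particle onward.

That walker stops either at a site that is red in both copies, where it leaves the particle, or at a particle of the opposite sign, and then the two annihilate. Red walkers act in the same way. Thus only one particle moves at a time, each move is a fresh random walk step, and opposite particles annihilate as soon as they meet.

A step of a $+$ particle is an extra blue step in $\eta$ or an extra red step in $\eta'$. A step of a $-$ particle is the reverse. Therefore
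$$u'_t(x)-u_t(x)\le\mathbb E\big[\text{number of steps from }x\text{ by }-\text{ particles in round }t\ \big|\ \mathcal F_t\big],\tag{9.1}$$
where $\mathcal F_t$ now records the past of both copies.

### 9.2. Opposite particles cannot stay close for long

Put $R=nr\ell$. We keep the following record, which does not affect the dynamics.

Suppose a $-$ particle is following nobody and is about to step from a site at distance at least $r\ell^2$ from $\partial U$. If some $+$ particle within distance $R/n$ has fewer than $\ell^5$ followers, the $-$ particle starts to *follow* one such particle. This *pursuit* ends when the first of the following occurs:

(a) their distance reaches $2R/n$;

(b) one of them comes within $2/n$ of $\partial U$;

(c) one of them is annihilated, or the last block ends.

**Lemma 9.1.** *The expected total number of steps taken by followers from sites within $C/n$ of $\Gamma$ is $\preceq nR\ell^5$.*

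*Proof.* Condition on the history at the start of a pursuit, and count only the steps of the two particles involved. In lattice units, their difference is a simple random walk on $\mathbb Z^2$. It can hit $0$ only by annihilation. The length of the pursuit has an exponential tail on the scale $R^2$.

The potential kernel of $\mathbb Z^2$ is nonnegative, harmonic off $0$, and equal to $\frac2\pi\log|x|+\text{const}+O(|x|^{-2})$ [LL, Section 4.4]. By optional stopping, (a) has probability at most $1-c/\Lambda$. For (b), a particle must travel a lattice distance of order $R\ell$. By Doob's inequality, this has probability $O(\ell^{-2})$. So (c) has probability at least $c/\Lambda$.

An annihilation ends at most $\ell^5+1$ pursuits. The end of the last block ends at most one for each particle. Particles are never created, so the expected number of pursuits is $\preceq n\ell^5$.

At its own $j$th step, a follower is within $C/n$ of $\Gamma$ with probability $O(j^{-1/2})$, by the Gaussian upper bound for planar walk. The expected number of such steps in one pursuit is thus $\preceq R$. ∎

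Let $\lambda_t(x)$ be the conditional expectation, given $\mathcal F_t$, of the number of steps from $x$ by followers in round $t$. Put
$$\Theta_i=\frac nT\sum_{t\in\text{block }i}\tilde\lambda_t\circ\gamma .$$
Lemma 9.1 gives $\sum_i\mathbb E\|\Theta_i\|_1\preceq nR\ell^5/T=r\ell^6/\delta$. So there is a deterministic $i\le r\ell^7/\delta$ with $\mathbb E\|\Theta_i\|_1\preceq1/\ell$. Shift time so that this is block $0$, and write $\Theta$ for $\Theta_i$. The common noise $\omega$ then starts no earlier than round $-r\ell^7n^2$.

### 9.3. Local ordering

**Lemma 9.2.** *The set $\{H\ge H'+\kappa,\ Z\le Z'-\kappa\}$ has negligible $\mathbb P\otimes dy$-measure.*

*Proof.* All means are taken under $\mathbb P\otimes dy$. We may discard the $y$ within $Cr\ell^2$ of $\{0,1\}$. Let $B_y$ be the disc of radius $r\ell/2$ about $\gamma(y)$. Let $f_y$ be $\hat p_r(y,\cdot)$ times a cutoff that is supported in $B_y$ and equals $1$ on the concentric disc of half the radius. Then $0\le f_y\le C/r$ and $\|f_y\|_{\rm Lip}\le n^{o(1)}$. By Lemma 4.1(i),
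$$\int_{|y-y'|>cr\ell}p_r(y,y')\,dy\le C/\ell.\tag{9.2}$$

We need three estimates.

1. By (9.2) and Lemma 4.2, $|n^{-1}\langle\eta_0-\eta_0',f_y\rangle-(H-H')|$ has negligible mean.
2. By (6.2), Doob's inequality and Lemma 6.3, $\max_{0\le t\le T}n^{-1}|\langle\eta_t-\eta_0,f_y\rangle|$ has mean at most $(\sqrt\delta+\delta\sqrt n)\,n^{o(1)}$. This is negligible. The same holds for $\eta'$.
3. At the start of any round of block $0$, each particle is at a wrong site of $\eta_0$ or $\eta_0'$, or at one of the $4T$ exit points of the block. The number of these sites within $4r\ell$ of $\gamma(y)$ has mean $\preceq r\ell(n+T)\preceq nr\ell^2$.

So, outside a set of negligible measure, $H\ge H'+\kappa$ implies the following at the start of every round of block $0$:

$(\ast)$ There are at least $c\kappa nr$ particles of sign $+$ in $B_y$, and at most $nr\ell^3$ particles within $4r\ell$ of $\gamma(y)$.

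During one round these counts change by at most two. Followers of $+$ particles in $B_y$ lie within $4r\ell$ of $\gamma(y)$. Since $c\kappa nr\ell^5\gg nr\ell^3$, some $+$ particle in $B_y$ always has room for another follower. Hence, under $(\ast)$, every step of a $-$ particle from $B_y$ is a step of a follower.

Condition $(\ast)$ for round $t$ is $\mathcal F_t$-measurable. So when it holds, (9.1) gives $u_t'-u_t\le\lambda_t$ on $B_y$. Averaging over the block, we get $z'-z\le\Theta$ within distance $cr\ell$ of $y$. Therefore
$$Z'-Z\le P_r\Theta(y)+\int_{|y-y'|>cr\ell}p_r(y,y')\big(|z|+|z'|\big)(y')\,m(y')\,dy' .$$
The right side has negligible mean, by (9.2) and Lemma 4.2(ii). Markov's inequality finishes the proof. ∎

*Proof of Proposition 4.5.* By Lemma 4.2(ii), we can choose a power $B$ of $\Lambda$ such that $\{|H|>B\}$ has measure at most $1/\Lambda$. Put $\pi_0=\kappa^2/B$, and define
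$$\beta_y(a)=\sup\{x:\ \mathbb P(H\le a,\ Z\ge x\mid\omega)\ge\pi_0\}.$$
This is nondecreasing in $a$. By construction,
$$\mathbb P(H\le a,\ Z>\beta_y(a)\mid\omega)\le\pi_0,\tag{9.3}$$
and $\mathbb P(H'\le a,\ Z'\ge\beta_y(a)\mid\omega)\ge\pi_0$ whenever $\beta_y(a)$ is finite.

By Lemma 9.2, outside a negligible set of pairs $(\omega,y)$, the event in that lemma has conditional probability at most $\pi_0^2$. For such pairs, conditional independence of the two copies gives
$$\mathbb P(H\ge a+\kappa,\ Z<\beta_y(a)-\kappa\mid\omega)\le\pi_0.\tag{9.4}$$

Discard the events in (9.3) and (9.4) for all $a\in\kappa\mathbb Z$ with $|a|\le B+1$. Their total measure is $O(B\pi_0/\kappa)=O(1/\Lambda)$. On what remains of $\{|H|\le B\}$, a grid point $a\in[H,H+\kappa)$ gives the upper bound in (4.1). A grid point $a\in(H-2\kappa,H-\kappa]$ gives the lower bound. ∎

## Appendix. Proofs of some earlier statements

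*Proof of Lemma 4.1.* Even periodic extension gives $(F,AF)=\iint(F(y)-F(y'))^2\mathcal J(y,y')\,dy\,dy'$, where
$$\mathcal J(y,y')=\frac\pi4\Big[\sin^{-2}\frac{\pi(y-y')}2+\sin^{-2}\frac{\pi(y+y')}2\Big]\asymp|y-y'|^{-2}.$$
We use [CK, Theorem 1.1]. It states that on an Ahlfors $d$-regular set, a symmetric jump form with kernel comparable to $|y-y'|^{-d-a}$, where $0<a<2$, has heat kernel comparable to $\min(s^{-d/a},s|y-y'|^{-d-a})$ for $s\le1$. Take $d=a=1$. The bound for $s\ge1$ then follows from the spectral gap of $A$. This proves (i).

For (ii) we may assume $s\le1$. The function $\zeta\mapsto P_\zeta\varphi(y)$ is analytic on $|\zeta-s|<s/2$. It is bounded there by $C\sqrt n$, since $P_{s/2}$ maps $L^2$ to $L^\infty$ with norm $O(s^{-1/2})$. It is bounded by $1$ on the real diameter. By the two-constants theorem, it is bounded by $C$ on $|\zeta-s|\le s/\Lambda$. Cauchy's estimate gives $\|AP_s\varphi\|_\infty\le C\Lambda/s$. The $L^1$ bound follows by duality.

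Let $F=P_s\varphi$, so that $\||\partial|F\|_\infty\preceq1/s$. The domain of $A$ is $H^1(0,1)$, which is preserved by multiplication by $m$. Since $\|A^2F\|_2\le Cn^2$, it follows that $\sum_jj^4F_j^2\le n^C$. Up to sign, $F'$ is the conjugate function of $|\partial|F$. Truncate its Fourier series at a large power of $n$. The tail is $O(1)$, and the conjugate Dirichlet kernel has $L^1$ norm $O(\Lambda)$. Hence $\|F'\|_\infty\preceq1/s$.

On $\{g>0\}$, the function $\hat F$ is the real part of a power series in $e^{-\pi\Psi}$. We have bounded the derivative of this series on the unit circle, and hence in the disc. The map $e^{-\pi\Psi}$ is Lipschitz on $\{g>0\}$, because it extends analytically across $\partial U$ with a simple zero at $x_B$. The other side is symmetric. ∎

*Proof of Lemma 5.1.* Since $o_B$ is a nearest vertex, the segment from $o_B$ to $x_B$ crosses no edge. Continue it to infinity outside $U$, and do the same for $o_R$. These two cuts divide the outer face into two pieces. The gradient of $g_n$ is the rotated gradient of a function $g_n^*$ on the faces. This function is harmonic at every square and equals $0$ and $1$ on the two outer pieces.

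Compare $g_n^*$ with the function that equals $g^*$ at the centers of the squares and has the same outer values. Let $\varrho$ be one plus the lattice distance to the nearer source. By Taylor expansion, the comparison function has discrete Laplacian $O(\varrho^{-4})$ at interior squares and $O(\varrho^{-1})$ at squares adjacent to the outer face.

Sum these errors against the Green function of the dual walk started in $\{|g|\le4\}$. The walk takes $O(n^2)$ steps and makes $O(1)$ visits to boundary squares, in expectation. So squares outside fixed small neighborhoods of the sources contribute $O(1/n)$.

From lattice distance $s\ge1$ from $\partial U$, the walk travels a fixed macroscopic distance before exiting with probability $O(s/n)$. To see this, use the strictly superharmonic barrier $-|\cdot-x_0|^{-1}$, where $x_0$ is the center of an exterior tangent disc. By symmetry, the Green function near the sources is therefore $O(s/n)$. The squares there contribute at most
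$$\frac Cn\Big(\sum_{\rm boundary}\varrho^{-1}+\sum_{\rm interior}\varrho^{-3}\Big)\le\frac{C\Lambda}n .$$

Thus $|g_n^*-g^*|\le C\Lambda/n$ on $\{|g|\le4\}$. The interior gradient estimate for discrete harmonic functions [LL, Section 6.3] and the Cauchy–Riemann equations give the edge bound. Summing it along paths that leave $\partial U$ transversally gives $|g_n-a_n-g|\le C\Lambda^2/n$ on the core. The claim off the core follows from the maximum principle. ∎

*Proof of Lemma 5.2.* We use Thomson's principle. Send a unit flow from $x$ to the uniform measure on a fixed square in $U$, by averaging over lattice paths that fan out from $x$ in an interior cone. At lattice distance $s$ from $x$, this flow is $O(1/(1+s))$. Its energy is $O(\Lambda)$. Subtracting the flow from $x'$ gives the first bound.

For the second bound, let $S=n/(4\Lambda)$. In the box of lattice radius $S$ about $x$, use the unit current of $\mathbb Z^2$ from $x$ to infinity. By the asymptotics of the potential kernel, this current has energy $\frac1{2\pi}\log S+O(1)$ in the box and carries $O(1/S)$ through each edge leaving it. Continue it to the fixed square by a flow of size $O(1/\max(s,S))$, whose energy is $O(\log\Lambda)$. Do the same for $x'$. The two boxes are disjoint, so all cross terms are $O(\log\Lambda)$. ∎

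*Proof of Lemma 5.3.* Let $f=\hat F$ and assume $\|F\|_*=1$. Let $\tilde f$ interpolate the restriction of $f$ to $U_n$. At distance $s/n$ from $\Gamma\cup\partial U$, interior estimates for harmonic functions give $|\nabla\tilde f-\nabla f|\le C/(1+s)$. Hence
$$\|\nabla\tilde f-\nabla f\|_{L^2(U)}\le C/\sqrt n .$$
Also, $\int_U|\nabla\tilde q|^2\le C\mathcal E(q)$.

The forms $\mathcal E(q,f)$ and $\int_U\nabla\tilde q\cdot\nabla\tilde f$ agree except for the contributions of $O(n)$ edges and triangles along $\partial U$. These total $O(\sqrt{\mathcal E(q)/n})$ in general, and $O(1/n)$ when $q=f$. Finally, conformal invariance and Green's formula in the strip give
$$\int_U\nabla\tilde q\cdot\nabla f=(\tilde q\circ\gamma,AF),\qquad\int_U|\nabla f|^2=(F,AF).$$
Both claims follow. ∎
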